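\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Co}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\J}{\mathcal J}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Solutions asymptotic to the Simons cone]{Foliation and classification of solutions of the Allen--Cahn equation asymptotic to the Simons cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu, Wang and Wei proved that the saddle solution of the Allen--Cahn equation in $\R^{2m}$ is stable for $m=4,5,6$. Lee and Sarnataro proved that it is a global minimizer for $m\ge4$, and left open whether it lies in a continuous family analogous to the Hardt--Simon foliation. We construct this family for every $m\ge4$. Its graphs fill $\R^{2m}\times(-1,1)$, and each member is a global minimizer satisfying a Hardy inequality. We then prove that every entire solution which has the Simons cone with multiplicity one as a blow-down is congruent to a member of the family. No symmetry, stability or decay rate is assumed. The results hold for all even double-well potentials with $W'''>0$ in $(0,1)$.
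\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The Allen--Cahn equation
\begin{equation}\label{AC}
\Delta u=W'(u),\qquad |u|<1\quad\text{in }\R^n,
\end{equation}
is the basic model of an interface between two phases. The standard potential is $W=\frac14(1-u^2)^2$. We allow every $W$ such that
\begin{equation}\label{W}
W\in C^4[-1,1]\text{ is even},\quad W(1)=W'(1)=0,\quad W'''>0\text{ in }(0,1).
\end{equation}
This is the class used by Cabr\'e \cite{C}. It contains the sine-Gordon potential $1+\cos\pi u$. Let $H$ be the increasing heteroclinic solution with $H(0)=0$, and put
\[
e_0=\int_\R H'^2,\qquad e(u)=\tfrac12|\nabla u|^2+W(u),\qquad
Q_u(\eta)=\int|\nabla\eta|^2+W''(u)\eta^2 .
\]
A solution is \emph{stable} if $Q_u\ge0$ on test functions. It is a \emph{global minimizer} if compactly supported perturbations cannot lower $\int e(u)$. In his work on the De Giorgi conjecture, Savin \cite{Sa} showed that global minimizers are one-dimensional when $n\le7$.

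The dimension restriction comes from minimal surfaces. From now on $n=2m$, and for $x=(x',x'')\in\R^m\times\R^m$ we write
\[
s=|x'|,\quad t=|x''|,\quad y=\frac{s+t}{\sqrt2},\quad z=\frac{s-t}{\sqrt2}.
\]
Functions of $(s,t)$ will be called \emph{invariant}. The Simons cone $\Co=\{z=0\}$ minimizes area for $m\ge4$ \cite{BDG}. It belongs to a foliation of $\R^n$ by minimizing hypersurfaces \cite{BDG,HS}. Simon and Solomon \cite{SS} proved that these leaves are, up to translation, the only minimal hypersurfaces asymptotic to $\Co$. The radial Jacobi fields of $\Co$ are $y^{-\alpha}$ and $y^{-\beta}$, where $\alpha<\beta$ are the roots of
\[
\gamma^2-(n-3)\gamma+n-2=0 .
\]
For $m\ge4$ we have $1<\alpha\le2$ and $\beta\geq3$.

The counterpart of $\Co$ for \eqref{AC} is the saddle solution $U$. It is invariant, odd under $s\leftrightarrow t$, and has the sign of $z$. Cabr\'e and Terra \cite{CT1} constructed it, and Cabr\'e \cite{C} proved its uniqueness. For the standard potential, $U$ is unstable when $m\le3$ \cite{Sch,CT1,CT2}. It is stable when $m\ge7$ by \cite{C}, and when $m=4,5,6$ by Liu, Wang and Wei \cite{LWW2}.

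Say that a solution \emph{has coefficient} $\lambda$ if, outside a compact set, it has the sign of $z-h$, where $h$ is a continuous function on $\Co$, extended constantly along normals, and
\[
h=-\lambda y^{-\alpha}+o(y^{-\alpha})\quad\text{as }y\to\infty .
\]
Let $W$ be the standard potential and $m\ge4$. Building on Pacard and Wei \cite{PW}, Liu, Wang and Wei \cite{LWW1} constructed a global minimizer with each coefficient $\lambda\in\R$. Recently Lee and Sarnataro \cite{LS} proved that $U$ is a global minimizer, and that it is the only one with coefficient $0$. They point out that the minimizers might still jump at other values of $\lambda$, and they leave the existence of a continuous foliating family open. Our first theorem provides this family.

\begin{theorem}\label{T1}
Let $m\ge4$ and assume \eqref{W}. There are invariant solutions $u_\tau$, $-1<\tau<1$, of \eqref{AC} with the following properties.
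\begin{enumerate}
\item[(i)] $u_\tau(0)=\tau$, $u_0=U$ and $u_{-\tau}(s,t)=-u_\tau(t,s)$.
\item[(ii)] The map $\tau\mapsto u_\tau$ is continuous in $C^2_{\rm loc}$ and strictly increasing at every point, and $u_\tau\to\pm1$ locally uniformly as $\tau\to\pm1$.
\item[(iii)] Each $u_\tau$ is a global minimizer, and
\begin{equation}\label{Hardy}
Q_{u_\tau}(\eta)\ge\frac14\int\frac{\eta^2}{|x|^2}\qquad\text{for all }\eta\in C_c^\infty(\R^n).
\end{equation}
\end{enumerate}
\end{theorem}

The second theorem is the analogue of the result of Simon and Solomon.

\begin{theorem}\label{T2}
Let $m\ge4$ and assume \eqref{W}. Let $v$ be a solution of \eqref{AC} such that, along some sequence $R_j\to\infty$,
\begin{equation}\label{BD}
R_j\,e(v)(R_jx)\,dx\rightharpoonup e_0\,\mathcal H^{n-1}|_{\Co}\quad\text{as measures}.
\end{equation}
Then $v=u_\tau\circ g$ for some $\tau$ and some isometry $g$ of $\R^n$. Conversely, every $u_\tau$ satisfies \eqref{BD} and has a coefficient $\lambda(\tau)$, which is strictly increasing in $\tau$.
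\end{theorem}

\begin{corollary}\label{cor}
For the standard potential, $m\ge4$ and each $\lambda\in\R$, exactly one solution of \eqref{AC} has coefficient $\lambda$. It is a global minimizer and depends continuously on $\lambda$.
\end{corollary}

In particular, \eqref{BD} by itself forces symmetry and minimality. Multiplicity one is needed, in view of the two-layer solutions in \cite{AKR}. The constant in \eqref{Hardy} is the Hardy constant $\frac{25}4-6$ of the Jacobi operator of the Simons cone in $\R^8$. Our method uses the reflection $s\leftrightarrow t$, so it does not cover the other Lawson cones.

We now describe the proofs. Following \cite{LS}, we split an invariant solution into its odd and even parts $S$ and $T$ and use their monotonicity in $y$ and $z$. The stability proofs in \cite{C,LWW2} rest on supersolutions whose main part is linear in $\nabla U$. We use instead a Picone identity with an explicit vector field that is nonlinear in the gradient, and we apply it to $S$ and $T$ separately. Only the signs of the derivatives enter, so no numerical estimate is needed. Thus monotonicity implies strict stability. Conversely, stability implies monotonicity. These two facts let us continue a branch of solutions in a ball without meeting a degenerate point, and the foliation is the limit of such branches. For Theorem \ref{T2}, we show that the nodal set solves the minimal surface equation up to an error that is small relative to its distance from the cone. The method of Allard and Almgren \cite{AA} then produces a coefficient, and we conclude by sliding.

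Section 2 contains the Hardy inequality, and Section 3 the proof of Theorem \ref{T1}. In Section 4 we study the nodal set at infinity. Theorem \ref{T2} and Corollary \ref{cor} are proved in Section 5.

\section{Estimates for the linearized operator}

Throughout, $m\ge4$. We extend $W$ to an even function on $\R$ by taking $W'''=W'''(1)$ on $[1,\infty)$. Then $W\in C^{3,1}$, $W''$ is nondecreasing on $[0,\infty)$, $W''(0)<0<W''(1)$, and $W'<0$ in $(0,1)$.

Let $\Omega=\{0<z<y\}$. The fields $e_y=\nabla y$ and $e_z=\nabla z$ are orthonormal. On invariant functions,
\[
\Delta=\partial_y^2+\partial_z^2+\frac{n-2}{y^2-z^2}(y\partial_y-z\partial_z).
\]
Differentiation gives
\begin{equation}\label{comm}
\Delta v_z=(\Delta v)_z+k_1v_z-k_2v_y,\qquad
\Delta v_y=(\Delta v)_y+k_1v_y-k_2v_z,
\end{equation}
where
\[
k_1=\frac{(n-2)(y^2+z^2)}{(y^2-z^2)^2},\qquad k_2=\frac{2(n-2)yz}{(y^2-z^2)^2}.
\]
Note that $k_1>k_2>0$ in $\Omega$. Set
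\[
D_1=\partial_z,\qquad D_2=\partial_z+\frac{4z}{y}\partial_y,\qquad\theta_1=\frac38,\qquad\theta_2=\frac58 .
\]
For an invariant function $v$ with $v_z>0$ and $v_y\ge0$, define, for $0\le z<y$,
\[
q=\frac zy,\quad\sigma=\frac{v_y}{v_z},\quad\xi=q\sigma,\quad\ell=1+4\xi,\quad
a(\xi)=\frac5{2\ell},\quad b(\xi)=\frac{5(1+2\xi)}{2\ell^2},
\]
\begin{equation}\label{Y}
E=e_y-\sigma e_z,\qquad Y_v=\nabla\log v_z+qa\,\nabla\sigma-\frac byE .
\end{equation}

\begin{lemma}\label{point}
Let $v$ be an invariant $C^3$ function with $v_z>0$ and $v_y\ge0$ in an open subset of $\Omega$. Then in that set
\[
\dv Y_v+|Y_v|^2\le\sum_{i=1}^2\theta_i\frac{D_i\Delta v}{D_iv}-\frac1{4y^2}.
\]
\end{lemma}

\begin{proof}
Write $Y_v=\nabla\log v_z+Z$. Then
\[
\dv Y_v+|Y_v|^2=\frac{\Delta v_z}{v_z}+\frac{\dv(v_z^2Z)}{v_z^2}+|Z|^2 .
\]
By \eqref{comm} and the identity $E\cdot\nabla v_z=v_z\sigma_z$,
\begin{align*}
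\frac{\dv(v_z^2\nabla\sigma)}{v_z^2}&=\frac{(\Delta v)_y-\sigma(\Delta v)_z}{v_z}-k_2(1-\sigma^2),\\
\frac{\dv(v_z^2E)}{v_z^2}&=\sigma_z+\frac{(n-2)(1+\xi)}{y(1-q^2)} .
\end{align*}
We also have $\nabla q=(e_z-qe_y)/y$ and $\nabla\xi=q\nabla\sigma+\sigma\nabla q$. Collecting terms, with primes denoting $d/d\xi$, we obtain
\begin{align*}
\dv Y_v+|Y_v|^2={}&\frac{(1-a\xi)(\Delta v)_z+qa(\Delta v)_y}{v_z}\\
&+\frac{(n-2)I+b+\xi b'+b^2+\sigma^2(b'+b^2)}{y^2}+J,
\end{align*}
where
\begin{align*}
I={}&\frac{1+q^2-2\xi-2a(q^2-\xi^2)}{(1-q^2)^2}-\frac{b(1+\xi)}{1-q^2},\\
J={}&q^2(a'+a^2)|\nabla\sigma|^2-\frac qy\big[(\xi a)'+b'+2ab\big]\sigma_y\\
&+\frac1y\big[(\xi a)'-b+\xi(b'+2ab)\big]\sigma_z .
\end{align*}
Since $D_2v=\ell v_z$, the first term is $\sum\theta_iD_i\Delta v/D_iv$. Next,
\[
a'+a^2=-\frac{15}{4\ell^2},\quad(\xi a)'=\frac5{2\ell^2},\quad b'=-\frac{5(3+4\xi)}{\ell^3},\quad b'+2ab=-\frac{5(1-2\xi)}{2\ell^3}.
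\]
Completing the square in $q\nabla\sigma$ gives
\begin{align*}
J&=-\frac{15q^2}{4\ell^2}|\nabla\sigma|^2-\frac{15\xi}{y\ell^3}\,q\sigma_y-\frac{15\sigma(1+2\xi)}{2y\ell^3}\,q\sigma_z\\
&\le\frac{15}{y^2\ell^4}\Big(\xi^2+\frac{\sigma^2(1+2\xi)^2}4\Big).
\end{align*}
As $\xi\ge0$, we have
\begin{gather*}
b'+b^2+\frac{15(1+2\xi)^2}{4\ell^4}=-\frac{5(1+8\xi+8\xi^2)}{\ell^4}<0,\\
b+\xi b'+b^2+\frac{15\xi^2}{\ell^4}=\frac{35+140\xi+160\xi^2}{4\ell^4}\le\frac{35}{4\ell^2},\\
I=-\frac{3(1+\xi+8\xi^3)}{2\ell^2(1-q^2)}-\frac{3q^2(1-\xi)^2}{\ell(1-q^2)^2}\le-\frac{3(1+\xi+8\xi^3)}{2\ell^2}.
\end{gather*}
Since $n-2\ge6$, the terms not involving $\Delta v$ add up to at most
\[
-\frac{1+36\xi+288\xi^3}{4\ell^2y^2}\le-\frac1{4y^2}.
\]
The last step uses $28\xi+288\xi^3\ge16\xi^2$.
\end{proof}

Write $u^*(x',x'')=u(x'',x')$. For an invariant solution of
\begin{equation}\label{mu}
\Delta u=W'(u)+\mu,\qquad\mu\in\R,
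\end{equation}
we set
\[
S=\frac{u-u^*}2,\qquad T=\frac{u+u^*}2,
\]
\[
V=\frac{W''(u^*)+W''(u)}2,\qquad K=\frac{W''(u^*)-W''(u)}2 .
\]
Differentiating \eqref{mu}, we find
\begin{equation}\label{sys}
\nabla\Delta S=V\nabla S-K\nabla T,\qquad\nabla\Delta T=V\nabla T-K\nabla S .
\end{equation}
Wherever $S\ge0\ge T$ we have $|u^*|\ge|u|$, and hence $K\ge0$. Any test function $\eta$, invariant or not, splits into its even and odd parts $\eta_e,\eta_o$ under $*$, and
\begin{equation}\label{Q}
Q_u(\eta)=2\int_\Omega|\nabla\eta_e|^2+|\nabla\eta_o|^2+V(\eta_e^2+\eta_o^2)-2K\eta_e\eta_o .
\end{equation}

\begin{proposition}\label{hardy}
Let $u$ be a bounded invariant solution of \eqref{mu} in $B_R$. Assume that $S_z>0$ and $S_y\ge0$ in $B_R\cap\{0\le z<y\}$. Assume also that either $T\equiv0$, or
\[
S\ge0\ge T,\qquad T_z>0,\qquad T_y\ge0\qquad\text{in }B_R\cap\Omega .
\]
Then $Q_u(\eta)\ge\frac14\int\eta^2/|x|^2$ for all $\eta\in H_0^1(B_R)$.
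\end{proposition}

\begin{proof}
The set $\{st=0\}$ has zero capacity, so we may assume that $\eta$ is smooth, compactly supported, and zero near this set. We use the Picone inequality
\begin{equation}\label{pic}
\int_\Omega|\nabla\varphi|^2+(\dv Y+|Y|^2)\varphi^2=\int_\Omega|\nabla\varphi-\varphi Y|^2\ge0,
\end{equation}
valid when $\varphi^2Y\cdot e_z=0$ on $\Co$. Since $S$ is odd in $z$, we have $Y_S\cdot e_z=0$ on $\Co$. If $T\equiv0$, then $K=0$. In that case we apply \eqref{pic} with $Y_S$ to both $\eta_e$ and $\eta_o$, and conclude by Lemma \ref{point}, \eqref{sys} and $y\le|x|$.

Otherwise let $r_i=D_iT/D_iS>0$. Lemma \ref{point} and \eqref{sys} give
\begin{align*}
\dv Y_S+|Y_S|^2&\le V-K\sum\theta_ir_i-\frac1{4y^2},\\
\dv Y_T+|Y_T|^2&\le V-K\sum\theta_ir_i^{-1}-\frac1{4y^2}.
\end{align*}
Apply \eqref{pic} to $(\eta_e,Y_S)$. Apply it also with $Y_T$ to functions in $C_c^\infty(B_R\cap\Omega)$ converging to $\eta_o$ in $H^1$, and pass to the limit by Fatou's lemma. By \eqref{Q},
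\[
Q_u(\eta)\ge2\int_\Omega K\sum\theta_i\big(r_i\eta_e^2+r_i^{-1}\eta_o^2-2\eta_e\eta_o\big)+\frac{\eta_e^2+\eta_o^2}{4y^2}\ge\int\frac{\eta^2}{4y^2}.\qedhere
\]
\end{proof}

It is known that $U_y>0$ and $U_t<0$ in $\Omega$ \cite{CT2,C}. Hence $U_z=U_y-\sqrt2\,U_t>0$ in $\Omega$. By Hopf's lemma, $U_z>0$ on $\Co\setminus\{0\}$ as well. Proposition \ref{hardy} therefore gives \eqref{Hardy} for $U$.

\section{Construction of the foliation}

We shall use two standard facts about solutions of \eqref{AC}; see \cite{BCN}.
\begin{enumerate}
\item[(F1)] If $v\ne0$ in $B_r(x_0)$, then $1-|v|$, $\nabla v$ and $D^2v$ are bounded at $x_0$ by $Ce^{-cr}$.
\item[(F2)] The only solution in $\{x_n>0\}$ with values in $(0,1]$ and zero boundary values is $H(x_n)$.
\end{enumerate}
For $R\ge1$ and $\mu\ge0$, consider the problem
\begin{equation}\label{ball}
\Delta u=W'(u)+\mu\ \text{ in }B_R,\qquad u=U\ \text{ on }\partial B_R .
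\end{equation}
The next lemma is a converse of Proposition \ref{hardy}. For the extremal entire minimizers with coefficient $0$, the corresponding signs were found in \cite{LS}.

\begin{lemma}\label{signs}
Let $u<U$ be an invariant solution of \eqref{ball} with $Q_u\ge0$ on $H_0^1(B_R)$. Then $u$ satisfies the hypotheses of Proposition \ref{hardy}.
\end{lemma}

\begin{proof}
Since $u<U$ and $u^*<-U$, we have $T<0$ in $B_R$. Let $G=B_R\cap\{z>0\}$. We claim that $0\le S\le U$ in $G$. Note that $S=U$ on $\partial G$.

At a point of $G$ where $S<0$, we have $u<u^*<-U<0$, so that
\[
\Delta S=\tfrac12\big(W'(u)-W'(u^*)\big)\le W''(U)S .
\]
Testing with $S^-\chi_G$ gives $Q_U(S^-\chi_G)\le0$. Thus $S\ge0$ in $G$, by \eqref{Hardy} for $U$. Because $W''$ is even and nondecreasing on $[0,\infty)$, it follows that
\[
\Delta S=\tfrac12\big(W'(S+T)+W'(S-T)\big)\ge W'(S)\quad\text{in }G.
\]
Where $S>U$, this gives $\Delta(S-U)\ge W''(U)(S-U)$. Testing with $(S-U)^+\chi_G$ proves the claim.

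The functions $T$ and $S-U$ are nonpositive in $G$ and vanish on the sphere. On $\partial B_R\cap\overline G$ their gradients are therefore nonnegative multiples of $x=ye_y+ze_z$. Hence $S_z,T_z,S_y,T_y\ge0$ there. On $\Co$ we have $T_z=S_y=0$ and $\partial_zS_z=\partial_zT_y=0$. By \eqref{comm} and \eqref{sys}, with $P=-\Delta+V+k_1$,
\begin{equation}\label{four}
\begin{aligned}
PS_z&=KT_z+k_2S_y,&PT_z&=KS_z+k_2T_y,\\
PS_y&=KT_y+k_2S_z,&PT_y&=KS_y+k_2T_z .
\end{aligned}
\end{equation}
Here $K\geq0$ and $k_2>0$. Let $f_1,\dots,f_4$ be the negative parts of $S_z,T_z,S_y,T_y$. Test each equation with the corresponding $f_i$. The set $\{t=0\}$ contributes nothing, because it has codimension $m\ge4$, the four functions are Lipschitz, and $k_1\le Ct^{-2}$. Adding the results, we get
\[
\int_G\sum_i\big(|\nabla f_i|^2+(V+k_1)f_i^2\big)-2K(f_1f_2+f_3f_4)-2k_2(f_1f_3+f_2f_4)\le0 .
\]
Now use $Q_u\ge0$ in the form \eqref{Q}, with $(\eta_e,\eta_o)=(f_1,f_2)$ and with $(\eta_e,\eta_o)=(f_4,f_3)$. This leaves $\int_G(k_1-k_2)\sum f_i^2\le0$. So all four derivatives are nonnegative.

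The function $S_z$ is even in $z$ and not identically zero. By \eqref{four} and the strong maximum principle, it is positive in $B_R\cap\{|z|<y\}$. Likewise, $T_z$ is either positive or identically zero in $B_R\cap\Omega$. In the second case \eqref{four} gives $T_y\equiv0$. Then $T\equiv0$, a contradiction.
\end{proof}

\begin{lemma}\label{branch}
Problem \eqref{ball} has a continuous, strictly decreasing branch of invariant solutions $u^\mu$, $0\le\mu<\infty$, with $u^0=U$. Each of them satisfies the hypotheses of Proposition \ref{hardy}. If $u^\mu(0)\ge-1$, then $-3\le u^\mu\le1$ and $\mu\le C$, with $C$ independent of $R$.
\end{lemma}

\begin{proof}
Start at $U$. As long as the first Dirichlet eigenvalue of $-\Delta+W''(u^\mu)$ is positive, the implicit function theorem continues the branch among invariant functions. Moreover $\partial_\mu u^\mu<0$, since $(-\Delta+W''(u^\mu))\partial_\mu u^\mu=-1$.

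At an interior minimum, $W'(u^\mu)\ge-\mu$. So the branch is bounded on bounded intervals. At a finite endpoint it would converge to an invariant solution $u<U$ with $Q_u\ge0$. By Lemma \ref{signs} and Proposition \ref{hardy}, the first eigenvalue of this solution is positive, and the branch continues. Hence it exists for all $\mu\geq0$, and Lemma \ref{signs} applies for every $\mu>0$.

The even part $T$ is nondecreasing along rays, so $T\ge u^\mu(0)$. If $u^\mu(0)\ge-1$, then $u^\mu=2T-(u^\mu)^*\ge-3$. Thus $\Delta u^\mu\ge\mu-C$. Comparison with a paraboloid gives $-1\le u^\mu(0)\le1-(\mu-C)R^2/(2n)$.
\end{proof}

\begin{lemma}\label{limit}
Let $u\le U$ be a bounded invariant solution of \eqref{mu} in $\R^n$, with $\mu\ge0$ and $u(0)>-1$. Suppose that $S_y,S_z,T_y,T_z\ge0$ in $\Omega$. Then $\mu=0$. Moreover, for some $h_\infty\in\R$, $u$ converges to $H(z-h_\infty)$ as $y\to\infty$, together with its first derivatives, locally uniformly in $z$.
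\end{lemma}

\begin{proof}
By monotonicity in $y$ and elliptic estimates, $u$ converges to a solution $u_\infty(z)$ of $u_\infty''=W'(u_\infty)+\mu$. By monotonicity of $S$ and $T$ in $z$, the limits $a_\pm=u_\infty(\pm\infty)$ exist. They are critical points of $W_\mu(r)=W(r)+\mu r$, and the first integral gives $W_\mu(a_+)=W_\mu(a_-)$.

From $u\le U$ and (F1) we get $a_-\le-1$ and $a_+\le1$. From $T\ge u(0)$ we get $a_++a_->-2$, so $a_+>-1$. Since $W_\mu$ is convex on $(-\infty,-1]$,
\[
W_\mu(a_-)\le W_\mu(-1)=-\mu\le\mu a_+\le W_\mu(a_+).
\]
Equality must hold throughout. This forces $\mu=0$ and $a_\pm=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{branch}, for each $R\geq1$ and $\tau\in(-1,0]$ there is a unique $\mu$ with $u^\mu(0)=\tau$. These solutions are uniformly bounded and increasing in $\tau$, and the values of $\mu$ are bounded. Along a sequence $R\to\infty$ they converge, for every rational $\tau$, to entire solutions $u_\tau$ of \eqref{mu}. By Lemma \ref{limit}, the limit of $\mu$ is $0$. The maximum principle then gives $|u_\tau|<1$.

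Put $u_{-1}=-1$. Harnack's inequality yields
\[
0\le u_{\tau'}-u_\tau\le C_r(\tau'-\tau)\quad\text{in }B_r,\qquad\text{for }\tau<\tau'.
\]
So the family extends continuously to all $\tau\in[-1,0]$. It is strictly increasing by the strong maximum principle. Inequality \eqref{Hardy} and the hypotheses of Lemma \ref{limit} pass to the limit for $-1<\tau\le0$. For $\tau>0$ we set $u_\tau=-u_{-\tau}^*$. This proves (i), (ii) and \eqref{Hardy}.

Minimality follows by the usual sliding argument. Let $v$ minimize the energy in a ball, with the boundary values of $u_\tau$. Then $|v|<1$ on the closed ball, so $v<u_{\tau'}$ for $\tau'$ near $1$. As $\tau'$ decreases, the strong maximum principle excludes a first contact while $\tau'>\tau$. Hence $v\le u_\tau$, and similarly $v\ge u_\tau$.
\end{proof}

\section{Estimates for the nodal set at infinity}

We begin with a maximum principle on one side of an interface. A similar barrier is used in \cite{LS}.

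\begin{lemma}\label{MP}
There are $\kappa,R_0,C>0$ with the following property. Let $d=\pm x_n$ or $d=\pm z$. Let $\mathcal O\subset\{d>-\kappa\}$ be open, and disjoint from $B_{R_0}$ if $d=\pm z$. Suppose that $w\in C^2(\mathcal O)\cap C(\overline{\mathcal O})$ is bounded and
\[
\Delta w\ge\V w-F,\qquad|\V-W''(H(d))|\le\kappa,\qquad F\ge0\qquad\text{in }\mathcal O .
\]
Then, for $x_0\in\mathcal O$,
\[
w(x_0)\le C\sup_{\partial\mathcal O}e^{-\kappa|x-x_0|}w^++C\sup_{\mathcal O}e^{-\kappa|x-x_0|}F .
\]
\end{lemma}

\begin{proof}
For $\psi=H+H'-\delta$ we have
\[
\psi''-W''(H)\psi=W'(H)-HW''(H)+\delta W''(H).
\]
The function $W'(r)-rW''(r)$ is negative on $(0,1]$, and $W''(0)<0$. For small $\delta>0$ there is thus $c_0>0$ such that $\psi\ge c_0$ and $\psi''-W''(H)\psi\le-c_0$ on $[-c_0,\infty)$. Since $W''(1)>0$, we can make $\psi$ constant near $+\infty$ and keep these properties. On the support of $\psi'(\pm z)$ we have $\Delta z=O(|x|^{-2})$.

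For $\kappa$ small and $R_0$ large, the function $\Phi=\psi(d)\exp\big(\kappa\sqrt{1+|x-x_0|^2}\big)$ therefore satisfies $\Delta\Phi-\V\Phi\le-c\Phi$. The estimate follows by examining a positive maximum of $w/\Phi$.
\end{proof}

The next lemma compares the mean curvatures of two nodal sets. It is a relative version of the second order estimates in \cite{WW,CM}. We write $x=(\bar x,x_n)$, and denote the Laplacian and the balls in $\bar x$ by $\bar\Delta$ and $\bar B_r$.

\begin{lemma}\label{local}
Let $\varepsilon>0$ be small and $\varrho=(\log\varepsilon)^2$. Let $v_1,v_2$ solve \eqref{AC}. Suppose that $v_i$ has the sign of $x_n-f_i(\bar x)$ in $B_\varrho$, where
\[
f_i(0)=0,\qquad\nabla f_i(0)=0,\qquad|D^2f_i|\le\varepsilon\ \text{ in }\bar B_\varrho .
\]
Put $N=\sup_{\bar B_\varrho}|D^2(f_1-f_2)|$. Then the mean curvatures $\mathbf H_i$ of the two graphs satisfy
\[
\|\mathbf H_1-\mathbf H_2\|_{C^{1/2}(\bar B_1)}\le\varepsilon^{3/4}N+Ce^{-c\varrho}.
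\]
\end{lemma}

\begin{proof}
Let $\varepsilon'=\varepsilon\varrho^2$, so that $|f_i|\le\varepsilon'$. Write $H=H(x_n)$. By (F1), (F2) and compactness, $v_i-H\to0$ uniformly in $B_{\varrho/2}$ as $\varepsilon\to0$. On $\{x_n=0\}$ we have $|v_i|\le C\varepsilon'$. Lemma \ref{MP}, applied in the two half balls, gives $|v_i-H|\le C\varepsilon'$ in $B_{\varrho/4}$. By Schauder estimates, the same bound holds in $C^{3,1/2}$ on unit balls in $B_{\varrho/5}$. Consequently $\|f_i\|_{C^{3,1/2}(\bar B_2)}\le C\varepsilon'$.

The difference $w=v_1-v_2$ solves $\Delta w=\V w$, where $\V-W''(H)$ is $O(\varepsilon')$ in $C^1(B_{\varrho/5})$. On the graph of $f_2$ we have $|w|\le C|f_1-f_2|\le CN\varrho^2$. Apply Lemma \ref{MP} on both sides of this graph. It follows that, on unit balls in $B_{\varrho/5}$,
\[
\|w\|_{C^{3,1/2}}\le M:=CN\varrho^2+Ce^{-c\varrho}.
\]

Let $\chi(x_n)$ be a cutoff equal to $1$ for $|x_n|\le\varrho/20$ and to $0$ for $|x_n|\ge\varrho/10$. By (F1), in $\bar B_{\varrho/10}\times\R$ we have
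\[
(\Delta-W''(H))(\chi w)=F,\qquad\|F\|_{C^1}\le M':=C\varepsilon'M+Ce^{-c\varrho}.
\]
Decompose $\chi w=\zeta(\bar x)H'+\phi$, with $\int\phi H'\,dx_n=0$. Then
\[
\bar\Delta\zeta=e_0^{-1}\int FH'\,dx_n,\qquad(\Delta-W''(H))\phi=F-H'\bar\Delta\zeta .
\]
In particular $\|\bar\Delta\zeta\|_{C^1}\le CM'$. The operator $-\partial_n^2+W''(H)$ has a spectral gap on the orthogonal complement of $H'$. Hence $P(\bar x)=\int\phi^2\,dx_n$ satisfies
\[
\bar\Delta P\ge cP-C\varrho M'^2,\qquad P\le C\varrho\qquad\text{in }\bar B_{\varrho/10}.
\]
By the maximum principle, $P\le C\varrho M'^2+Ce^{-c\varrho}$ in $\bar B_3$. After decreasing $c$, interior estimates give $\|\phi\|_{C^{2,1/2}(B_2)}\le C\varrho M'$. Therefore
\[
\|\bar\Delta w(\cdot,0)\|_{C^{1/2}(\bar B_1)}\le C\varrho M'.
\]

Finally, $v_i(\bar x,f_i)=0$ implies
\[
w(\bar x,f_1)=-(f_1-f_2)\int_0^1\partial_nv_2\big(\bar x,f_2+\theta(f_1-f_2)\big)\,d\theta .
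\]
In $C^{2,1/2}(\bar B_1)$, the integral is $H'(0)+O(\varepsilon')$ and the left side is $w(\cdot,0)+O(\varepsilon'M)$. Thus
\[
f_1-f_2=-w(\cdot,0)/H'(0)+O(\varepsilon'M)\quad\text{in }C^{2,1/2}(\bar B_1).
\]
Also $\mathbf H_1-\mathbf H_2=\bar\Delta(f_1-f_2)+O(\varepsilon'M)$ in $C^{1/2}(\bar B_1)$. Its norm is therefore at most $C\varrho M'\le C\varepsilon\varrho^5N+Ce^{-c\varrho}$, which proves the lemma.
\end{proof}

We recall the spectrum of the Jacobi operator
\[
\J=\partial_y^2+\frac{n-2}y\partial_y+\frac{\Delta_\Gamma+n-2}{y^2}
\]
of $\Co$, where $\Gamma$ is the link; see \cite{SS}. The eigenvalues of $-\Delta_\Gamma$ are $2i(i+m-2)+2j(j+m-2)$, $i,j\ge0$. It follows that the only degrees of homogeneous Jacobi fields in $[-\alpha,1]$ are $-\alpha$, $0$ and $1$. The corresponding fields are the multiples of $y^{-\alpha}$, the infinitesimal translations, and the infinitesimal rotations.

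Let $\Sigma=\{v=0\}$. We shall use the following condition.
\begin{enumerate}
\item[(G)] In any fixed annulus centered at $0$, and for all large $R$, the set $R^{-1}\Sigma$ is a normal graph over a rotated copy of $\Co$, which may depend on $R$. The graph function tends to $0$ in $C^1$ as $R\to\infty$.
\end{enumerate}

\begin{lemma}\label{G}
Condition \eqref{BD} implies {\rm(G)}.
\end{lemma}

\begin{proof}
By Modica's monotonicity formula \cite{M}, $r^{1-n}\int_{B_r}e(v)$ is nondecreasing. By \eqref{BD} it is bounded. By Hutchinson and Tonegawa \cite{HT}, every limit of the measures $R\,e(v)(Rx)\,dx$ as $R\to\infty$ is $e_0$ times the weight of a stationary integral varifold. This varifold is a cone, since its density ratios are constant. By \cite{HT} and (F1), $R^{-1}\Sigma$ converges to its support in the local Hausdorff sense.

The set of all such limits is connected, and the rotated copies of $\Co$ form a nonempty closed subset of it. This subset is also open. Indeed, by Allard's theorem \cite{Al}, the link of a nearby stationary integral cone is a small smooth graph over $\Gamma$. All Jacobi fields of $\Gamma$ come from rotations, so this link is a rotation of $\Gamma$ \cite{AA}. Hence every limit is a rotated copy of $\Co$ with multiplicity one.

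We now use Wang's regularity theorem \cite[Theorem 9.1]{Wa}. It provides a constant $\delta_0>0$ with the following property. If $v(x_0)=0$, $r$ is large, and $\int_{B_r(x_0)}e(v)\le(1+\delta_0)e_0\omega_{n-1}r^{n-1}$, then $\Sigma\cap B_{cr}(x_0)$ is a graph with a uniform scale-invariant $C^{1,\theta}$ bound. This applies near every regular point of the limit cone, and turns Hausdorff convergence into $C^1$ convergence.
\end{proof}

\begin{proposition}\label{expansion}
Let $v$ solve \eqref{AC} and satisfy {\rm(G)}. After an isometry of $\R^n$, the solution $v$ has a coefficient $\lambda$, and for some $\delta>0$,
\[
h=-\lambda y^{-\alpha}+O(y^{-\alpha-\delta}).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: curvature estimate.} By the strong maximum principle, $v$ changes sign across $\Sigma$. By (G), (F1) and (F2), $v$ is $C^3$-close to a one-dimensional solution near distant points of $\Sigma$. So $\Sigma$ is of class $C^3$ outside a ball, and its second fundamental form $A$ tends to $0$.

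We claim that $|A|\le C/|x|$. If not, point selection gives $P_j\in\Sigma$ and radii $r_j\le|P_j|$ such that
\[
\varepsilon_j=|A(P_j)|\to0,\qquad\varepsilon_jr_j\to\infty,\qquad|A|\le2\varepsilon_j\ \text{ in }B_{r_j}(P_j).
\]
Apply Lemma \ref{local} with $v_2$ one-dimensional. It shows that the mean curvature of $\Sigma$ is $O(\varepsilon_j^{7/4})$ in $C^{1/2}$ in $B_{r_j/2}(P_j)$. The mean curvature of $\varepsilon_j(\Sigma-P_j)$ is then $O(\varepsilon_j^{1/4})$ in $C^{1/2}$. By Schauder estimates, a subsequence of these surfaces converges in $C^2_{\rm loc}$. The limit has $|A(0)|=1$, but it is a hyperplane by (G). This proves the claim.

By the same lemma, the mean curvature of $R^{-1}\Sigma$ is $O(R^{-1/4})$ in $C^{1/2}$ on fixed annuli. So the convergence in (G) holds in $C^{2,1/2}$.

\emph{Step 2: the equation for the height.} Write $\Sigma$ as the normal graph of $h$ over a cone congruent to $\Co$, whose vertex we take as origin. Let $h_R(p)=h(Rp)/R$. Denote by $\|h\|_R$ and $\|h\|_R^*$ the $C^{2,1/2}$ norms of $h_R$ on $\{\frac12\le|p|\le2\}$ and on $\{\frac14\le|p|\le4\}$. We claim that, if $R$ is large and $\|h\|_R^*$ is small, then for every $k$
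\begin{equation}\label{Jh}
\|\J h_R\|_{C^{1/2}(\frac12\le|p|\le2)}\le C\big(R^{-1/4}+\|h\|_R^*\big)\|h\|_R^*+C_kR^{-k}.
\end{equation}

Let $P\in\Sigma$ lie over a point with $R/2\le|p|\le2R$. Translate the cone by at most $R\|h\|_R^*$, and rotate it about $P$ by an angle $O(\|h\|_R^*)$, so that it becomes tangent to $\Sigma$ at $P$. The new cone is the nodal set of a copy $v_2$ of $U$, and its mean curvature is zero. After scaling by $R^{-1}$, the two surfaces are $C\|h\|_R^*$-close in $C^2$ near $P$. So Lemma \ref{local} applies at $P$, with $\varepsilon=C/R$ and $N\le C\|h\|_R^*/R$.

The $C^{1/2}$ norm of the mean curvature of $\Sigma$ is thus at most $CR^{-7/4}\|h\|_R^*+C_kR^{-k}$. Scaling by $R^{-1}$ multiplies this norm by at most $CR^{3/2}$. The mean curvature of the graph of $h_R$ is $\J h_R$ up to sign and quadratic terms. This proves \eqref{Jh}.

\emph{Step 3: uniqueness of the blow-down.} Here we follow the method of \cite{AA}. Fix $\delta\in(0,\frac14)$ such that $1$ is the only degree of a homogeneous Jacobi field in $[1-\delta,1+\delta]$. For $j\ge j_0$, let $\varepsilon_j$ be the minimum of $\|h\|_{2^j}$ over rotated copies of $\Co$, attained at $\Co_j$. By Step 1, $\varepsilon_j\to0$. Since consecutive annuli overlap, $\Co_j$ and $\Co_{j+1}$ differ by a rotation of size $O(\varepsilon_j+\varepsilon_{j+1})$.

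Suppose that $2^{\delta l}\varepsilon_l\to\infty$ along a sequence of indices $l$. For each such $l$, let $j$ maximize $i\mapsto2^{-\delta|i-l|}\varepsilon_i$. Then
\[
2^{\delta j}\varepsilon_j\ge2^{\delta l}\varepsilon_l\to\infty,\qquad\varepsilon_i\le2^{\delta|i-j|}\varepsilon_j\quad\text{for all }i\ge j_0 .
\]
Let $h$ be the height over $\Co_j$. Summing the rotations gives $\|h\|_{2^i}\le C2^{\delta|i-j|}\varepsilon_j$. This holds for $i-j$ in any fixed bounded range once $j$ is large, with $C$ independent of the range. By \eqref{Jh} and Schauder estimates, a subsequence of $h_{2^j}/\varepsilon_j$ converges in $C^{2,1/2}_{\rm loc}$ to a Jacobi field $\zeta$ with
\[
|\zeta|\le C\max(y^{1-\delta},y^{1+\delta}).
\]
By separation of variables, $\zeta$ is an infinitesimal rotation. Rotating $\Co_j$ by $\varepsilon_j\zeta$ then gives a cone for which $\|h\|_{2^j}=o(\varepsilon_j)$. This contradicts the definition of $\varepsilon_j$.

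Hence $\varepsilon_j\le C2^{-\delta j}$, and the cones $\Co_j$ converge at the same rate. After a rotation, $\Sigma$ is a graph over $\Co$ outside a ball, with $\|h\|_R\le CR^{-\delta}$.

\emph{Step 4: expansion.} In this step, $h=O(y^\gamma)$ means $\|h\|_R\le CR^{\gamma-1}$. If this holds with $\gamma\le1-\delta$, then \eqref{Jh} gives $\J h=O(y^{\gamma-\delta-2})$ in the corresponding weighted $C^{1/2}$ norm. Let $\gamma'\in[\gamma-\delta,\gamma)$ not be the degree of a homogeneous Jacobi field. By the standard linear theory on cones \cite{CHS}, $h$ is a finite sum of homogeneous Jacobi fields with degrees in $(\gamma',\gamma]$, plus $O(y^{\gamma'})$.

After finitely many such steps we reach $h=x_0\cdot e_z+O(y^{-\delta'})$, with $x_0\in\R^n$ and $0<\delta'<1$. The height of $\Co+x_0$ over $\Co$ is $x_0\cdot e_z+O(y^{-1})$. After a translation, therefore, $h=O(y^{-\delta'})$. Finitely many further steps give the stated expansion, with a smaller $\delta$. Exchanging $x'$ and $x''$ if necessary, we may assume that $v>0$ above the graph.
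\end{proof}

\section{Classification of the solutions}

If a solution $v$ has a coefficient, then (F1) and (F2) show that
\begin{equation}\label{toH}
v-H(z)\to0\quad\text{uniformly as }|x|\to\infty,
\end{equation}
and that \eqref{BD} holds.

The solutions $u_\tau$ have coefficients. Indeed, let $\tau\le0$. Then $u_\tau<0$ for $z<0$, and $\partial_zu_\tau=S_z+T_z\ge0$ in $\Omega$. By Lemma \ref{limit}, the nodal set is, for large $y$, a graph $z=h(y)$ with $h\to h_\infty$ and $h'\to0$. So (G) holds, and Proposition \ref{expansion} applies. Since $h$ is bounded, the cone given by that proposition is a translate $\Co+x_0$, and $x_0\cdot e_z=h_\infty$ on $\Gamma$. This forces $x_0=0$. The case $\tau>0$ follows by reflection. Thus the nodal set of each $u_\tau$ has height
\begin{equation}\label{htau}
h_\tau=-\lambda(\tau)y^{-\alpha}+O(y^{-\alpha-\delta}).
\end{equation}
Since the family is increasing, $\lambda$ is nondecreasing.

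\begin{lemma}\label{strict}
The function $\lambda(\tau)$ is strictly increasing.
\end{lemma}

\begin{proof}
Suppose that $\tau<\tau'$ and $\lambda(\tau)=\lambda(\tau')$. The function $w=u_{\tau'}-u_\tau>0$ solves $\Delta w=\V w$, where $\V$ is the difference quotient of $W'$. By \eqref{toH}, $\V-W''(H(z))\to0$ at infinity. We first show that $w$ decays fast, and then contradict \eqref{Hardy}.

By \eqref{htau} and Lemma \ref{MP}, applied on both sides of $\{u_\tau=0\}$, we have $w=O(|x|^{-\alpha-\delta})$ for some $\delta>0$. Let $u$ be $u_\tau$ or $u_{\tau'}$. Apply Lemma \ref{MP} to $\pm(u-H(z))$ in $\{0<|z|<y/2\}$, outside a large ball, with $F=|H'(z)\Delta z|\le Cy^{-2}$. Together with interior estimates, this shows that $u-H(z)$ and its first two derivatives are $O(y^{-\alpha})$ for $|z|\le y/3$.

Put $\Theta=\partial_z(u_\tau+u_{\tau'})$. In this region, \eqref{comm} and Taylor's formula give
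\begin{align*}
(\Delta-\V)\Theta&=k_1\Theta-k_2\partial_y(u_\tau+u_{\tau'})+O(w^2+w|w_z|)\\
&=2(n-2)y^{-2}H'(z)+o(y^{-2}),
\end{align*}
because $\alpha>1$. For the same reason, $\Theta_y=o(y^{-1})$. Let $\chi(z/y)$ be a cutoff equal to $1$ for $|z|\le y/4$ and to $0$ for $|z|\ge y/3$. For $\gamma\in(\alpha,\beta)$ and $b>0$, set
\[
\Phi_{\gamma,b}=\chi y^{-\gamma}\Theta+b|x|^{-\gamma-2}.
\]
The terms involving derivatives of $\chi$ are exponentially small by (F1). Hence
\[
(\Delta-\V)\Phi_{\gamma,b}=|x|^{-\gamma-2}\big[2(\gamma-\alpha)(\gamma-\beta)H'(z)-bW''(H(z))+o(1)\big].
\]
For each small $b>0$, this is negative outside a ball. Also $\Phi_{\gamma,b}\ge cy^{-\gamma}$ on $\Co$ outside a ball. Lemma \ref{MP}, applied to $-\Phi_{\gamma,b/2}$, gives $\Phi_{\gamma,b/2}\ge-Ce^{-c|x|}$. So $\Phi_\gamma:=\Phi_{\gamma,b}$ is a positive strict supersolution outside a ball.

Fix $\gamma\in(\frac{n-3}2,\beta)$ and $\gamma'\in(\alpha,\min\{\alpha+\delta,\beta\})$. Take $R$ large, and choose $M$ with $w<M\Phi_\gamma$ on $\partial B_R$. Since $w/\Phi_{\gamma'}\to0$ along $\Co$, there is a least $\varepsilon\ge0$ such that
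\[
w\le M\Phi_\gamma+\varepsilon\Phi_{\gamma'}\quad\text{on }\Co\setminus B_R .
\]
By Lemma \ref{MP}, this inequality holds in all of $\R^n\setminus B_R$. If $\varepsilon>0$, equality is attained at a point of $\Co$ with $|x|>R$, contrary to the maximum principle. Therefore
\begin{equation}\label{fast}
w\le M\Phi_\gamma\le C|x|^{-\gamma}\big(e^{-c|z|}+|x|^{-2}\big)\quad\text{for }|x|\geq R.
\end{equation}

Now let $\tilde\tau\in(\tau,\tau')$ and $\tilde w=u_{\tilde\tau}-u_\tau$, so that $0<\tilde w<w$. Since $\gamma>2$, \eqref{fast} and continuity of the family give $\sup|x|^2\tilde w\to0$ as $\tilde\tau\to\tau$. Let $\chi_r$ be a standard cutoff of $B_r$ in $B_{2r}$. From $\Delta\tilde w=(W''(u_\tau)+O(\tilde w))\tilde w$ and \eqref{Hardy},
\[
\frac14\int\frac{\chi_r^2\tilde w^2}{|x|^2}\le Q_{u_\tau}(\chi_r\tilde w)\le\int|\nabla\chi_r|^2\tilde w^2+C\int\chi_r^2\tilde w^3 .
\]
For $\tilde\tau$ close to $\tau$, the last term is absorbed on the left. By \eqref{fast}, the remaining term is $O(r^{n-3-2\gamma})$, which tends to $0$ as $r\to\infty$. So $\tilde w\equiv0$, a contradiction.
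\end{proof}

\begin{proposition}\label{slide}
If a solution $v$ of \eqref{AC} has a coefficient $\lambda_0$, then $v=u_\tau$ for some $\tau$.
\end{proposition}

\begin{proof}
We first show that $\lambda_0<\lambda(\tau)$ implies $v<u_\tau$. Take $R$ so large that, outside $B_R$, we have $u_\tau>0$ and $|z|<\kappa$ on $\{v=0\}$, and both $v$ and $u_\tau$ are close to $H(z)$.

Suppose that $\tau'\ge\tau$ and $v\le u_{\tau'}$ on $\overline{B_R}$. The open set $\mathcal O=\{v>u_{\tau'}\}$ meets neither $\overline{B_R}$ nor $\{v=0\}$. In $\mathcal O$ we have $u_\tau\le u_{\tau'}<v$, so $u_{\tau'}$ is close to $H(z)$ as well. Lemma \ref{MP}, applied to $v-u_{\tau'}$ in $\mathcal O\cap\{\pm v>0\}$, shows that $\mathcal O$ is empty. By the strong maximum principle, $v<u_{\tau'}$ everywhere.

The set of $\tau'\in[\tau,1)$ with $v\le u_{\tau'}$ on $\overline{B_R}$ is therefore both open and closed. It contains all $\tau'$ near $1$. Hence it contains $\tau$, and $v<u_\tau$. In the same way, $\lambda_0>\lambda(\tau)$ implies $v>u_\tau$.

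By Lemma \ref{strict}, there is $\tau_0\in[-1,1]$ such that $\lambda(\tau)>\lambda_0$ for $\tau>\tau_0$ and $\lambda(\tau)<\lambda_0$ for $\tau<\tau_0$. Letting $\tau\to\tau_0$ in the inequalities just proved, we find first that $\tau_0\ne\pm1$, because $|v|<1$, and then that $v=u_{\tau_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If $v$ satisfies \eqref{BD}, then by Lemma \ref{G} and Proposition \ref{expansion} it has a coefficient after an isometry. Proposition \ref{slide} identifies it with some $u_\tau$. The converse statements were proved at the beginning of this section and in Lemma \ref{strict}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Uniqueness and minimality follow from Proposition \ref{slide}, Lemma \ref{strict} and Theorem \ref{T1}. By \cite{LWW1}, every real number is the coefficient of some solution. So $\tau\mapsto\lambda(\tau)$ is an increasing bijection from $(-1,1)$ onto $\R$, and hence a homeomorphism.
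\end{proof}

\end{document}
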